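\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hk}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Spec}{Spec}
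\DeclareMathOperator{\Frac}{Frac}

\title{Group algebras of finite reductive groups deform to separable algebras at very good primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Donald--Flanigan conjecture for finite reductive groups at very good non-defining primes, and for $\mathrm{GL}_n(q)$ and $\mathrm{GU}_n(q)$ at all non-defining primes. We deform the Frobenius endomorphism in a presentation by Soergel bimodules, and we split the generic fibre with the matrix decomposition that Rostam used for Yokonuma--Hecke algebras. We deduce that every non-simple block has non-zero first Hochschild cohomology at these primes.
\end{abstract}

\section*{Introduction}

The group algebra $kG$ of a finite group is separable exactly when the characteristic $\ell$ of $k$ does not divide $|G|$. In 1974, Donald and Flanigan \cite{DoFl} conjectured that separability can always be restored by a deformation. More precisely, for $k$ large enough there should be a $k[[t]]$-algebra, free as a module, which reduces to $kG$ at $t=0$ and is separable over $k((t))$. The usual lift to characteristic zero is not a solution, since the deformation has to remain in characteristic $\ell$.

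Donald and Flanigan treated abelian groups. The conjecture was then proved for groups with a cyclic Sylow subgroup \cite{Sch} or a normal abelian one \cite{GeSc1}, for dihedral groups \cite{ErSc}, for symmetric groups \cite{GeSc2}, for classical Weyl groups and certain wreath products \cite{GGS}, and for the quaternion group \cite{BaGi}. For the symmetric group, the solution is the Iwahori--Hecke algebra. For a finite reductive group over $\mathbb{F}_q$, Hecke algebras only describe some corners of the group algebra, and letting $q$ vary changes the order of the group. To our knowledge, the conjecture was open even for the family $\mathrm{GL}_n(q)$.

One of these corners is the Yokonuma--Hecke algebra. Following Brundan and Kleshchev \cite{BrKl}, Rostam \cite{Ro} presented its cyclotomic versions in type A by weight idempotents, nilpotent variables and intertwiners. The underlying quiver is disconnected, so the intertwiners between different components are invertible. Multiplying them along minimal length coset representatives, he identified the algebra with a sum of matrix algebras over smaller algebras of the same kind \cite[\S6]{Ro}, and recovered an isomorphism of Lusztig \cite{Lu}.

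The whole group algebra can be reached one categorical level higher. Eteve \cite{Et1,Et2} and Zhu \cite{Zh} showed that its derived category is the trace of Frobenius on the monodromic Hecke category. That category is described by Soergel bimodules \cite{BeYu,BeRi,Go,DLYZ}. Building on Lusztig and Yun \cite{LuYu}, Eteve used this description to study the Jordan decomposition \cite{Et3}, and then to make the Frobenius generic for unipotent representations \cite{Et4}.

Our main result, Theorem~\ref{thm:main}, proves the Donald--Flanigan conjecture for every connected reductive group over $\mathbb{F}_q$ and every prime $\ell\nmid q$ which is \emph{pretty good} (see \S\ref{ss:groups}). This includes all very good primes, and all primes for $\mathrm{GL}_n(q)$ and $\mathrm{GU}_n(q)$. There is no restriction on the defect groups. The idea is to produce by deformation the disconnectedness that is given from the start in \cite{Ro}. (Webster \cite{We} separates eigenvalues in quiver Hecke algebras in a similar spirit.) The fixed points of Frobenius on the formal dual torus all coincide in characteristic $\ell$. We pull them apart by a perturbation which commutes with the Weyl group but does not respect the group law. The matrix decomposition then lets us count the simple modules of the generic fibre, and this count forces separability. We do not treat the defining characteristic, bad primes, $\mathrm{SL}_n$ and $\mathrm{SU}_n$ when $\ell\mid n$, or the Suzuki and Ree groups.

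The paper is organised as follows. Section~\ref{s:setting} contains the definitions and states the presentation of the group algebra that we use. We deform it in Section~\ref{s:deform}, establish the matrix decomposition in Section~\ref{s:matrix}, and prove the main theorem in Section~\ref{s:main}. The presentation is essentially known, but hypotheses vary in the literature, so in Section~\ref{s:presentation} we derive the exact form we need from the trace theorem.

\section{Setting}\label{s:setting}

Let $\ell$ be a prime. Let $\OO$ be the ring of integers of a finite extension of $\mathbb{Q}_\ell$, large enough for the finitely many groups that we will meet. We write $\varpi$ for a uniformiser and $k$ for the residue field.

\subsection{Separable deformations}

\begin{definition}
Let $A$ be an $\OO$-algebra, free of finite rank. A \emph{separable deformation} of $A$ is an algebra $\widetilde A$ over $\OO[[t]]=\OO[[t_1,\dots,t_m]]$, free of finite rank, such that $\widetilde A/(t)\simeq A$ and $\widetilde A\otimes\Frac k[[t]]$ is separable.
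\end{definition}

If a group $\Gamma$ acts on $A$ and $c\in Z^2(\Gamma,Z(A)^\times)$, we write $A\rtimes_c\Gamma=\bigoplus_\gamma Au_\gamma$ for the crossed product. Thus $u_\gamma a=\gamma(a)u_\gamma$ and $u_\gamma u_{\gamma'}=c(\gamma,\gamma')u_{\gamma\gamma'}$.

\begin{lemma}\label{lem:permanence}
\begin{enumerate}[(i)]
\item If $A$ has a separable deformation, it has one with $m=1$.
\item Having a separable deformation passes to finite products, direct factors and Morita equivalent algebras.
\item Assume that $Z(A)/\mathrm{rad}\,Z(A)$ is a product of copies of $k$, and that a finite $\ell'$-group $\Gamma$ acts on a separable deformation $\widetilde A$. Then every $A\rtimes_c\Gamma$ has a separable deformation.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The separable locus in $\Spec k[[t]]$ is open, so it contains a set $\{f\neq0\}$ with $f$ non-zero. Substitute powers of a single variable for the $t_i$, chosen so that $f$ remains non-zero.

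(ii) Products are clear. The other algebras have the form $e\,\mathrm{Mat}_N(A)\,e$. The idempotent $e$ lifts, and a corner of a separable algebra is separable.

(iii) The group $1+\mathrm{rad}\,Z(A)$ is pro-$\ell$. So, up to a coboundary, the values of $c$ are combinations of the block idempotents whose coefficients are roots of unity. Block idempotents lift uniquely to central idempotents of $\widetilde A$, hence $c$ lifts. The algebra $\widetilde A\rtimes_c\Gamma$ is separable over $\Frac k[[t]]$ by Maschke's argument.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $A$ be an algebra which is free of finite rank over a noetherian local domain. Assume that its special fibre $A_0$ is symmetric, and let $n=\dim A_0/[A_0,A_0]$. If the geometric generic fibre $A_1$ has at least $n$ simple modules, then $A_1$ is semisimple.
\end{lemma}

\begin{proof}
The number of simple $A_1$-modules is the dimension of $A_1/([A_1,A_1]+\mathrm{rad}\,A_1)$. The module $A/[A,A]$ is generated by $n$ elements and has rank at least $n$. Hence it is free of rank $n$, and $\mathrm{rad}\,A_1\subseteq[A_1,A_1]$. By freeness, a symmetrising form of $A_0$ lifts to $A$. The lift is non-degenerate and vanishes on the ideal $\mathrm{rad}\,A_1$, which is therefore zero.
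\end{proof}

\subsection{Finite reductive groups}\label{ss:groups}

Let $\G$ be a connected reductive group over $\mathbb{F}_q$ with Frobenius endomorphism $F$, where $\ell\nmid q$. An $F$-stable Borel pair gives a root datum $(X,\Phi,Y,\Phi^\vee)$, positive roots $\Phi^+$ and a Weyl group $W$. On $Y$, the map $F$ is $q$ times an automorphism of finite order. We write $X_\ell=X\otimes\Z_\ell$ and $Y_\ell=Y\otimes\Z_\ell$.

\emph{We assume throughout that $\ell$ is pretty good}: for every subset $\Psi\subseteq\Phi$, the groups $X/\Z\Psi$ and $Y/\Z\Psi^\vee$ have no $\ell$-torsion. Very good primes are pretty good, pretty good primes are good, and every prime is pretty good for $\mathrm{GL}_n$ \cite{He}.

A \emph{subsystem} is a subset $\Psi\subseteq\Phi$ stable under its own reflections. It has a Weyl group $W_\Psi$, positive roots $\Psi^+=\Psi\cap\Phi^+$ and simple reflections $\Sigma_\Psi$.

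\begin{definition}
A \emph{datum} is a pair $(\Psi,\varphi)$, where $\Psi$ is a subsystem and $\varphi\in WF$ is such that $q^{-1}\varphi$ permutes the coroots of $\Psi^+$.
\end{definition}

A datum defines a reductive group over $\mathbb{F}_q$ with root datum $(X,\Psi,Y,\Psi^\vee)$, whose Frobenius acts on $Y$ by $\varphi$. The prime $\ell$ is pretty good for this group. We denote its group of rational points by $H(\Psi,\varphi)$.

\begin{theorem}[Geck--Hiss \cite{GeHi}, Geck \cite{Ge}]\label{thm:basic}
Let $\mathbf H$ be a connected reductive group over $\mathbb{F}_q$. Assume that $\ell$ is good for $\mathbf H$ and does not divide $q\,|Z(\mathbf H)/Z(\mathbf H)^\circ|$. Then the restrictions of the unipotent characters to the $\ell'$-elements are linearly independent.
\end{theorem}

This applies to every $H(\Psi,\varphi)$.

Let $R=\OO[[Y_\ell]]$ be the completed group algebra, with group elements $e^y$. It is a power series ring over $\OO$, on which $W$ and $F$ act by automorphisms. We set $a_\alpha=e^{\alpha^\vee}-1$. A \emph{point} is a homomorphism $x$ to a domain, and automorphisms act on points by $gx=x\circ g^{-1}$. For a subsystem $\Psi$, with $S=R^{W_\Psi}$, we have the following facts.
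\begin{enumerate}[(R1)]
\item For $\alpha\in\Phi$, the elements $f-s_\alpha(f)$ generate the ideal $a_\alpha R$. The $R^{s_\alpha}$-module $R$ has basis $1,e^y$, where $y\in Y_\ell$ satisfies $\langle\alpha,y\rangle=1$.
\item The ring $S$ is a power series ring over $\OO$, and $R$ is free over $S$. With $d=\prod_{\alpha\in\Psi^+}a_\alpha$, the formula $\sum_{w\in W_\Psi}w(fg/d)$ defines a perfect pairing $R\times R\to S$.
\item The stabiliser of a point $x$ in $W_\Psi$ is the Weyl group of $\Psi_x=\{\alpha\in\Psi:x(a_\alpha)=0\}$.
\end{enumerate}
The first is a direct computation. For the others, replace $X$ by $\Z\Psi+NX$ for a suitable $N$ prime to $\ell$. This makes $X/\Z\Psi$ torsion-free without changing $Y_\ell$. Then (R2) is obtained by completion from the Pittie--Steinberg theorem (\cite{St1}, \cite[\S1]{KaLu}), and (R3) follows from (R1) and Steinberg's connectedness theorem \cite{St2}.

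\subsection{Twisted traces}

Let $\C$ be an additive monoidal category, linear over a commutative ring, with product written $MN$. Let $\Theta$ be a monoidal autoequivalence. The \emph{twisted trace} $\Tr(\C,\Theta)$ has the same objects as $\C$. Its module of morphisms from $M$ to $N$ is the quotient of $\bigoplus_Z\Hom(ZM,N\Theta Z)$ by the relations
\begin{equation}\label{eq:trace}
[Z,f\circ gM]=[Z',N\Theta g\circ f]\qquad\text{for }g:Z\to Z'\text{ and }f:Z'M\to N\Theta Z.
\end{equation}
The composition is $[Z',f']\circ[Z,f]=[Z'Z,\,f'\Theta Z\circ Z'f]$. This module of morphisms is the homology in degree $0$ of the Hochschild complex $C(M,N)$, whose terms are
\begin{equation}\label{eq:hochschild}
C_n(M,N)=\bigoplus_{Z_0,\dots,Z_n}\Hom(Z_0,Z_1)\otimes\dots\otimes\Hom(Z_{n-1},Z_n)\otimes\Hom(Z_nM,N\Theta Z_0).
\end{equation}
If $\C$ has an additive generator $P$, the homology is unchanged when we only allow $Z_i=P$.

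\subsection{Soergel bimodules}\label{ss:soergel}

Let $(\Psi,\varphi)$ be a datum and $S=R^{W_\Psi}$. Let $\B(\Psi)$ be the category of $R$-bimodules generated, under tensor products, sums and summands, by
\[
B_s=R\otimes_{R^s}R\qquad(s\in\Sigma_\Psi).
\]
Let $P$ be the sum of the products $B_{s_1}\cdots B_{s_n}$ over all words of length $n\leq|\Psi^+|$. An automorphism $g$ of $R$ which normalises $\Sigma_\Psi$ acts on $\B(\Psi)$ by transport of structure. We denote this functor by $g_*$, and we identify $g_*B_s$ with $B_{gsg^{-1}}$ through $g\otimes g$. We define
\[
A(\Psi,\varphi)=\End_{\Tr(\B(\Psi),\varphi_*)}(P).
\]
This is an $S$-algebra. Any subgroup of $W$ which preserves $\Psi^+$ and commutes with $\varphi$ acts on it.

The following theorem is proved in Section~\ref{s:presentation}; compare \cite{Et3,Et4}.

\begin{theorem}\label{thm:presentation}
\begin{enumerate}[(a)]
\item The object $P$ is an additive generator of $\B(\Psi)$, and the morphism spaces are free over $R$.
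\item The complex $C(P,P)$ has no homology in positive degrees. The algebra $A(\Psi,\varphi)$ is Morita equivalent to the sum of the unipotent blocks of $\OO H(\Psi,\varphi)$.
\item Let $x:R\to\overline{\mathbb{Q}}_\ell$ be an $\OO$-linear point fixed by $W_\Psi$ and $\varphi$. Under the equivalence in (b), the irreducible characters on which $S$ acts through $x$ are the products of the unipotent characters with one linear character of $\ell$-power order.
\item The algebra $\OO\G^F$ is Morita equivalent to a finite product of algebras $A(\Psi,\varphi)\rtimes_c\Gamma$. In each factor, $\Gamma$ is an $\ell'$-subgroup of $W$ which preserves $\Psi^+$ and commutes with $\varphi$.
\end{enumerate}
\end{theorem}

\section{Deformation of the Frobenius endomorphism}\label{s:deform}

The definition of $A(\Psi,\varphi)$ uses $\varphi$ only as a ring automorphism of $R$, so we are free to perturb it. For $\Lambda=\OO[[t_1,\dots,t_m]]$ we set $R_\Lambda=\Lambda[[Y_\ell]]$. If $g$ is a $\Lambda$-automorphism of $R_\Lambda$, we write
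\[
\Fix(g)=\Spec R_\Lambda/(g(f)-f:f\in R_\Lambda).
\]
Our first goal is the following theorem.

\begin{theorem}\label{thm:theta}
For some $m$ there is a $\Lambda$-automorphism $\theta$ of $R_\Lambda$ with the following properties.
\begin{enumerate}[(i)]
\item It commutes with $W$ and is the identity modulo $(t)$.
\item For each $\varphi\in WF$, the scheme $\Fix(\theta\varphi)$ is finite and flat over $\Lambda$, and \'etale over the two primes $(\varpi)$ and $(t)$.
\end{enumerate}
\end{theorem}

\subsection{Definition of the perturbation}

\begin{lemma}\label{lem:permutation}
The $\Z_\ell W$-module $Y_\ell$ is a direct summand of a permutation module.
\end{lemma}

\begin{proof}
For $(\omega,\mu)\in X_\ell\times Y_\ell$, consider the map $y\mapsto\sum\langle\omega',y\rangle\mu'$, where $(\omega',\mu')$ runs over the $W$-orbit of $(\omega,\mu)$. It is equivariant and factors through a permutation module.

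We choose one pair for each irreducible component of $\Phi$. For a classical component we take lifts of the first fundamental weight and coweight, which exist since $\ell$ is pretty good. For an exceptional component we take a long root and its coroot. The resulting map kills the coroots of the other components. On the coroots of the chosen component it is the following scalar:
\[
\begin{array}{c|ccccccc}
\text{type}&A&B,C,D&G_2&F_4&E_6&E_7&E_8\\\hline
\text{scalar}&1&2&6&12&24&36&60
\end{array}
\]
These scalars are units since $\ell$ is good. Hence some linear combination $E$ of our maps is the identity on $\Phi^\vee$. The map $1-E$ factors through $Y_\ell/\Z_\ell\Phi^\vee$, which is free with trivial action. So the identity factors through a permutation module.
\end{proof}

Write the identity of $Y_\ell$ as $Y_\ell\to M\xrightarrow{\beta}Y_\ell$, with $M$ a permutation module. Sending each basis element $b$ of $M$ to $e^{\beta(b)}-1$, we get an equivariant map $Y_\ell\to R$. It sends $y$ to $e^y-1$ modulo the square of the augmentation ideal. It therefore provides \emph{coordinates in which $W$ acts linearly}: we may regard $R$ as the ring of power series in a vector $v\in X_\ell\otimes\OO$.

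Let $\nu_1,\dots,\nu_m$ be a basis of the module of $W$-equivariant polynomial maps $X_\ell\to X_\ell$ of degree at most $3|W|^2$. We define $\theta$ as the substitution
\[
v\longmapsto v+\sum_{i=1}^mt_i\nu_i(v).
\]
It satisfies Theorem~\ref{thm:theta}(i).

\begin{lemma}\label{lem:jet}
Let $K$ be a field over $\OO$ and $v_0\in X_\ell\otimes K$. Some $K$-linear combination $\nu$ of the $\nu_i$ vanishes at $v_0$ and has differential $\mathrm{id}$ there.
\end{lemma}

\begin{proof}
Let $W_0$ be the stabiliser of $v_0$. Choose a polynomial $f$ of degree less than $|W|$ which is $1$ at $v_0$ and $0$ on the rest of the orbit. Then $h=\prod_{w\in W_0}w(3f^2-2f^3)$ is $W_0$-invariant, takes the same values on the orbit, and has zero differential along the orbit. Let $\nu$ be the sum of the $W/W_0$-translates of the $W_0$-equivariant map $v\mapsto h(v)(v-v_0)$. It is equivariant, has degree at most $3|W|^2$, and has the required value and differential.

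By Lemma~\ref{lem:permutation}, the polynomial maps of bounded degree form a summand of a permutation module. Their invariants thus commute with base change, so $\nu$ is a combination of the $\nu_i$.
\end{proof}

\subsection{Separation of the fixed points}\label{ss:separation}

\begin{proof}[Proof of Theorem~\ref{thm:theta}(ii)]
Modulo $(t)$, the ring of $\Fix(\theta\varphi)$ is the group algebra over $\OO$ of $Y_\ell/(\varphi-1)Y_\ell$. This group is finite, since the eigenvalues of $\varphi$ have absolute value $q$. Hence the scheme is finite over $\Lambda$. Its equations are
\begin{equation}\label{eq:fixed}
v+\sum_it_i\nu_i(v)-\sigma(v)=0,
\end{equation}
where the series $\sigma$ expresses $\varphi^{-1}$ and does not involve $t$. There are as many equations as variables, so the scheme is flat. Its fibre at $(t)$ is given by a group algebra in characteristic zero, hence is \'etale.

Let $n$ be the number of points of the geometric fibre at $(\varpi)$. By flatness, no geometric fibre over $\Spec k[[t]]$ has more than $n$ points. Choose a domain $D$, finite over $k[[t]]$, over which these $n$ points are defined, and let $K=\Frac D$. Suppose that one of them, say $v_0$, is not reduced.

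By Lemma~\ref{lem:jet}, there are $b_i\in D$ such that $\sum b_i\nu_i$ vanishes at $v_0$, with differential $b\cdot\mathrm{id}$ and $b\neq0$. Pull back the scheme along $k[[t]]\to D[[u]]$, $t_i\mapsto t_i+ub_i$, and then to $K[[u]]$. By Hensel's lemma it splits into $n$ finite flat local pieces. The piece through $v_0$ has degree at least $2$ and contains the constant section $v_0$. Along this section the Jacobian matrix of \eqref{eq:fixed} is $J+ub\cdot\mathrm{id}$, with $J$ independent of $u$. This matrix is invertible over $K((u))$, so the section is a reduced point there. The piece therefore has at least two geometric points over $K((u))$. We have found a fibre with more than $n$ points, a contradiction.
\end{proof}

Let $\Lambda'$ be the integral closure of $\Lambda$ in a finite extension of $\Frac\Lambda$ over which the generic fibres of all the $\Fix(\theta\varphi)$ split. It is a complete local domain, finite over $\Lambda$. We fix primes $\eta$ above $(\varpi)$ and $\xi$ above $(t)$. Over $\Lambda'$, each $\Fix(\theta\varphi)$ is, as a set, the union of its sections, by flatness. Let $\mathcal X$ be the set of all these sections $x:R_{\Lambda'}\to\Lambda'$, for all $\varphi\in WF$. It is finite and stable under $W$ and $\theta F$.

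\begin{proposition}\label{prop:distinct}
For $\pp\in\{\eta,\xi\}$, reduction modulo $\pp$ is injective on $\mathcal X$. In particular, it preserves stabilisers in $W$.
\end{proposition}

\begin{proof}
Let $\bar x$ be the reduction of a section of $\Fix(\theta\varphi)$. Let $N$ be the closed subscheme defined by the $a_\alpha$ for $\alpha\in\Phi_{\bar x}$. Its ring is $\Lambda'[[Y_\ell/\Z_\ell\Phi_{\bar x}^\vee]]$, a power series ring since $\ell$ is pretty good. The automorphism $\theta\varphi$ permutes the reflections which fix $\bar x$, so it preserves $N$ by (R1). Its fixed scheme in $N$ is finite, and it is flat by the same count of equations as before. Hence $\bar x$ is the reduction of a section $x$ of $N\cap\Fix(\theta\varphi)$. By (R3), $x$ and $\bar x$ have the same stabiliser.

Let $x'$ be a section of $\Fix(\theta w\varphi)$, with $w\in W$, which also reduces to $\bar x$. Then $w$ fixes $\bar x$, so it fixes $x$. Now $x$ and $x'$ are two sections of $\Fix(\theta w\varphi)$ which meet at an \'etale point. Thus $x=x'$.
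\end{proof}

\subsection{Flatness}

Let $(\Psi,\varphi)$ be a datum. We repeat the construction of \S\ref{ss:soergel} over $R_\Lambda$, with $\theta\varphi$ in place of $\varphi$. We denote the resulting algebra by $\widetilde A(\Psi,\varphi)$.

The ring $S_\Lambda=R_\Lambda^{W_\Psi}$ is flat over $S$, so the new spaces of bimodule morphisms are obtained from the old ones by tensoring with $S_\Lambda$. Taking $g=f\cdot\mathrm{id}$ in \eqref{eq:trace}, we see that $\widetilde A(\Psi,\varphi)$ is killed by the ideal
\[
I=(\theta\varphi(f)-f:f\in S_\Lambda).
\]
It is a quotient of the finite $S_\Lambda$-module $\Hom(PP,PP)$, and modulo $I$ the relations \eqref{eq:trace} are $S_\Lambda$-bilinear in $(f,g)$. Hence the construction commutes with reduction modulo $(t)$, with extension to $\Lambda'$, and with completion at a prime containing $I$.

\begin{proposition}\label{prop:flat}
The algebra $\widetilde A(\Psi,\varphi)$ is free of finite rank over $\Lambda$, and reduces to $A(\Psi,\varphi)$ modulo $(t)$.
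\end{proposition}

\begin{proof}
Two field-valued points of $R_\Lambda$ which agree on $S_\Lambda$ are $W_\Psi$-conjugate. So, as a set,
\begin{equation}\label{eq:support}
\Spec S_\Lambda/I\ \text{ is the image of }\ \bigcup_{w\in W_\Psi}\Fix(\theta w\varphi).
\end{equation}
Therefore $S_\Lambda/I$ and $\widetilde A=\widetilde A(\Psi,\varphi)$ are finite over $\Lambda$.

Let $\widetilde C$ be the complex \eqref{eq:hochschild} over $\Lambda$, with all objects equal to $P$. Its terms are flat and $H_0(\widetilde C)=\widetilde A$. Hence $H_1(\widetilde C\otimes_\Lambda k)$ surjects onto $\mathrm{Tor}_1^\Lambda(\widetilde A,k)$. But $\widetilde C\otimes_\Lambda k=C(P,P)\otimes_\OO k$. By Theorem~\ref{thm:presentation}(b), $C(P,P)$ is a flat resolution of a free $\OO$-module, so this $H_1$ vanishes. Thus $\widetilde A$ is free.
\end{proof}

\section{Decomposition along the fixed points}\label{s:matrix}

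In this section we adapt the decomposition of \cite[\S6]{Ro} to twisted traces.

\subsection{Minimal elements}\label{ss:minimal}

Let $W_\Psi$ act transitively on a set $\oo$. Assume that we are given subsystems $\Psi_x\subseteq\Psi$, for $x\in\oo$, such that $\Psi_{wx}=w\Psi_x$ and $W_{\Psi_x}$ fixes $x$. We write $l$ for the length function of $W_\Psi$, and
\[
n_x(w)=\#\{\alpha\in\Psi_x^+:w\alpha<0\}.
\]
We say that $w$ is \emph{minimal at $x$} if $n_x(w)=0$. The next lemma is well known, see \cite{Lu,LuYu}.

\begin{lemma}\label{lem:minimal}
\begin{enumerate}[(i)]
\item We have $n_x(vw)\leq n_{wx}(v)+n_x(w)$, with equality if $l(vw)=l(v)+l(w)$.
\item Minimal elements are stable under composition and inversion. Each coset $wW_{\Psi_x}$ contains exactly one element which is minimal at $x$.
\item The simple roots of $\Psi_x^+$ are the roots $\pi^{-1}\alpha$, where $\pi$ is minimal at $x$ and $\alpha\in\Psi_{\pi x}$ is simple in $\Psi^+$.
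\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by comparing inversion sets. Minimality means $w\Psi_x^+=\Psi_{wx}^+$. This gives (ii), and shows that the roots in (iii) are simple. Conversely, let $\beta$ be simple in $\Psi_x^+$, so that $n_x(s_\beta)=1$. In a reduced word for $s_\beta$, let $\pi$ be the longest right factor which is minimal at $x$, and let $s_\alpha$ be the next letter. Then $\pi^{-1}\alpha$ lies in $\Psi_x^+$ and is inverted by $s_\beta$, so it equals $\beta$.
\end{proof}

\subsection{Matrix categories}

\begin{lemma}\label{lem:matrix}
Assume that the unit of $\C$ is a finite sum of orthogonal idempotent objects $\one_x$, permuted by $\Theta$. Fix an index $o$. Assume that each $\one_x\C\one_o$ contains an object $\psi_x$ with an inverse in $\one_o\C\one_x$. Then
\[
\Tr(\C,\Theta)\simeq\Tr(\one_o\C\one_o,\Theta_o),\qquad\text{where }\Theta_o(Z)=\psi_{\Theta o}^{-1}\,\Theta(Z)\,\psi_{\Theta o}.
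\]
\end{lemma}

\begin{proof}
Consider the functor $M\mapsto M\psi_{\Theta o}^{-1}$ from right to left. Only objects $Z$ of $\one_o\C\one_o$ contribute to morphisms between objects of $\one_o\C\one_{\Theta o}$. Moreover,
\[
\Hom(ZM\psi_{\Theta o}^{-1},N\psi_{\Theta o}^{-1}\Theta Z)=\Hom(ZM,N\Theta_oZ).
\]
So the functor is fully faithful.

Now let $M\in\one_x\C\one_{x'}$. Its identity in the trace is the sum of the classes of the maps $\one_zM\to M\one_{\Theta z}$. So $M$ becomes zero unless $x'=\Theta x$. In that case, $Z=\psi_x^{-1}$ gives an isomorphism from $M$ to $\psi_x^{-1}M\Theta(\psi_x)$, which lies in $\one_o\C\one_{\Theta o}$.
\end{proof}

\subsection{Decomposition theorem}

Let $(\Psi,\varphi)$ be a datum and $\pp\in\{\eta,\xi\}$. Each $\theta\varphi$-stable $W_\Psi$-orbit $\oo\subseteq\mathcal X$ gives a section of $\Spec S_{\Lambda'}/I$. These sections cover it by \eqref{eq:support}, and they are disjoint over $\Lambda'_\pp$ by Proposition~\ref{prop:distinct}. We get a decomposition into $\Lambda'_\pp$-free algebras
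\begin{equation}\label{eq:orbits}
\widetilde A(\Psi,\varphi)\otimes_\Lambda\Lambda'_\pp=\prod_\oo\widetilde A_{\pp,\oo}.
\end{equation}
The decompositions for $\eta$ and $\xi$ agree over $\Frac\Lambda'$. We denote by $A(\Psi,\varphi)[\pp,\oo]$ the fibre of $\widetilde A_{\pp,\oo}$ over an algebraic closure of the residue field of $\pp$.

\begin{theorem}\label{thm:matrix}
Let $x\in\oo$. There is a datum $(\Psi_x,\varphi_x)$ such that $\theta\varphi_x$ fixes $x$ and, for both $\pp=\eta$ and $\pp=\xi$, the algebras
\[
A(\Psi,\varphi)[\pp,\oo]\qquad\text{and}\qquad A(\Psi_x,\varphi_x)[\pp,\{x\}]
\]
are Morita equivalent.
\end{theorem}

\begin{proof}
By (R3) and Lemma~\ref{lem:minimal}, for $z\in\oo$ there is a unique $\pi_z\in W_\Psi$ which is minimal at $x$ and sends $x$ to $z$. We set $\varphi_x=\pi_{\theta\varphi x}^{-1}\varphi$. Then $\theta\varphi_x$ fixes $x$, and $q^{-1}\varphi_x$ permutes the coroots of $\Psi_x^+$.

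Let $\widehat S$ be the completion of $S_{\Lambda'}$ at the prime defined by $x$ modulo $\pp$. By Proposition~\ref{prop:distinct}, the primes of $R_{\Lambda'}$ above it are indexed by $\oo$. Hence
\[
\widehat R=R_{\Lambda'}\otimes\widehat S=\prod_{z\in\oo}\widehat R_z,\qquad\widehat S=\widehat R_x^{\,W_{\Psi_x}}.
\]
In particular, $\widehat S$ is also the corresponding completion for the subsystem $\Psi_x$. Let $\C$ be the category of $\widehat R$-bimodules generated by the completed $B_s$. By flatness of completion, its morphisms are obtained by base change. Its unit is the sum of the objects $\one_z=\widehat R_z$.

For $w\in W_\Psi$, let $\widehat R^{(w)}$ be the invertible bimodule given by the graph of $w$. For $s\in\Sigma_\Psi$ we have
\begin{equation}\label{eq:split}
B_s\one_z\simeq
\begin{cases}
\one_z\oplus\widehat R^{(s)}\one_z&\text{if }sz\neq z,\\
\widehat R_z\otimes_{\widehat R_z^s}\widehat R_z&\text{if }sz=z.
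\end{cases}
\end{equation}
Set $\psi_z=\widehat R^{(\pi_z)}\one_x$. By Lemma~\ref{lem:minimal}(i), each letter of a reduced word for $\pi_z$ moves the current point. So $\psi_z$ and its inverse are products of invertible summands from the first case of \eqref{eq:split}, and they belong to $\C$.

If $sz\neq z$, then $s\pi_z=\pi_{sz}$ and $\psi_{sz}^{-1}\widehat R^{(s)}\psi_z\simeq\one_x$. If $sz=z$, then
\[
\psi_z^{-1}B_s\psi_z\simeq\widehat R_x\otimes_{\widehat R_x^r}\widehat R_x,\qquad r=\pi_z^{-1}s\pi_z.
\]
By Lemma~\ref{lem:minimal}(iii), these $r$ are exactly the simple reflections of $\Psi_x$. Thus $\one_x\C\one_x$ is the completed category attached to $\Psi_x$.

Conjugation by $\psi_z$ is transport of structure along $\pi_z$. So Lemma~\ref{lem:matrix} gives
\[
\Tr(\C,(\theta\varphi)_*)\simeq\Tr(\one_x\C\one_x,(\theta\varphi_x)_*).
\]
The endomorphism algebras of additive generators on the two sides are therefore Morita equivalent, linearly over $\Lambda'_\pp$. We conclude by taking geometric fibres at $\pp$.
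\end{proof}

\section{Deformation theorem}\label{s:main}

\subsection{Statement}

\begin{theorem}\label{thm:main}
Let $\G$ be a connected reductive group over $\mathbb{F}_q$, and let $\ell\nmid q$ be a pretty good prime. There is an algebra $\mathbf A$ over the one-variable ring $\OO[[t]]$, free of rank $|\G^F|$, such that
\[
\mathbf A/t\mathbf A\simeq\OO\G^F\qquad\text{and}\qquad
\mathbf A\otimes\overline{k((t))}\simeq\prod_{\chi\in\mathrm{Irr}(\G^F)}\mathrm{Mat}_{\chi(1)}\bigl(\overline{k((t))}\bigr).
\]
In particular, the Donald--Flanigan conjecture holds for $\G^F$ in characteristic $\ell$.
\end{theorem}

If $Z$ is a central $\ell'$-subgroup, then $\OO[\G^F/Z]$ is a direct factor of $\OO\G^F$. With Lemma~\ref{lem:permanence} we obtain the following list.

\begin{corollary}
Let $\ell\nmid q$. The Donald--Flanigan conjecture holds for $\mathrm{GL}_n(q)$ and $\mathrm{GU}_n(q)$. For $\G$ simple, split or not, it holds for $\G^F$ and its central quotients in the following cases:
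\begin{itemize}
\item type $A_{n-1}$, if $\ell\nmid n$;
\item types $B$, $C$ and $D$, if $\ell\geq3$;
\item types $G_2$, $F_4$, $E_6$ and $E_7$, if $\ell\geq5$;
\item type $E_8$, if $\ell\geq7$.
\end{itemize}
\end{corollary}

Linckelmann \cite{Li} asked whether $\mathrm{HH}^1(b)\neq0$ for every block $b$ with non-trivial defect groups. The relation between outer derivations and separable deformations goes back to Gerstenhaber and Green, see \cite{GGS}.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:main}, let $b$ be a non-simple block of $\bar k\G^F$. Then the algebraic group $\mathrm{Out}(b)$ has positive dimension, and $\mathrm{HH}^1(b)\neq0$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:permanence}, in the variety of algebra structures $b$ lies in the boundary of the orbit of a semisimple algebra $b'$. Since $\dim Z(b')\leq\dim Z(b)$, we have
\[
\dim\mathrm{Der}(b)\geq\dim\mathrm{Aut}(b)>\dim\mathrm{Aut}(b')=\dim b'-\dim Z(b')\geq\dim b-\dim Z(b).
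\]
The last number is the dimension of the group of inner automorphisms, and also of the space of inner derivations.
\end{proof}

\subsection{Counting the simple modules}

\begin{proposition}\label{prop:separable}
For every datum, $\widetilde A(\Psi,\varphi)$ is a separable deformation of $A(\Psi,\varphi)$.
\end{proposition}

\begin{proof}
Let $n(\pp,\oo)$ be the number of simple modules of $A(\Psi,\varphi)[\pp,\oo]$. We claim that
\begin{equation}\label{eq:count}
n(\eta,\oo)\geq n(\xi,\oo).
\end{equation}
By Theorem~\ref{thm:matrix}, we may assume that $\oo=\{x\}$. Choose representatives $e_i$ of the conjugacy classes of primitive idempotents of $A(\Psi,\varphi)$, and lift them to $\widetilde A(\Psi,\varphi)$. Consider the matrix $M$ with entries
\[
M_{ij}=\mathrm{rank}\ e_i\widetilde A_{\pp,\oo}e_j.
\]
It is the same for $\pp=\eta$ and $\pp=\xi$, since it can be computed over $\Frac\Lambda'$.

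At $\eta$ we have $M=U^{\mathrm T}CU$. Here $C$ is the Cartan matrix of $A(\Psi,\varphi)[\eta,\oo]$, and $U$ records how the $e_i$ split into primitive idempotents. Hence $\mathrm{rank}\,M\leq n(\eta,\oo)$.

At $\xi$ we have $M=D^{\mathrm T}D$. Here $D$ consists of the rows of the decomposition matrix of $H(\Psi,\varphi)$ indexed by the characters on which $S$ acts through $x$ modulo $\xi$. A linear character of $\ell$-power order is trivial on $\ell'$-elements. So, by Theorem~\ref{thm:presentation}(c), these rows are those of the unipotent characters. They are linearly independent by Theorem~\ref{thm:basic}. Hence $\mathrm{rank}\,M=n(\xi,\oo)$, which proves \eqref{eq:count}.

We now sum \eqref{eq:count} over the orbits in \eqref{eq:orbits}. The geometric fibre at $(\varpi)$ has at least $n$ simple modules, where $n$ is the number of ordinary irreducible characters in the unipotent blocks of $H(\Psi,\varphi)$. The special fibre $A(\Psi,\varphi)\otimes k$ is Morita equivalent to the sum of these blocks over $k$. It is therefore symmetric, and its quotient by commutators has dimension $n$. We conclude by Proposition~\ref{prop:flat} and Lemma~\ref{lem:criterion}, applied over $\Lambda/\varpi$.
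\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Consider a factor $A(\Psi,\varphi)\rtimes_c\Gamma$ in Theorem~\ref{thm:presentation}(d). The group $\Gamma$ commutes with $\theta\varphi$, so it acts on $\widetilde A(\Psi,\varphi)$. By Proposition~\ref{prop:separable} and Lemma~\ref{lem:permanence}, the algebra $\OO\G^F$ has a separable deformation $\mathbf A$ in one variable.

The separable locus of $\mathbf A$ in $\Spec\OO[[t]]$ is open and connected, and it contains $(\varpi)$ and $(t)$. Over this locus, $\mathbf A$ is an Azumaya algebra over a finite \'etale centre. So the sizes of the matrix factors are the same in all geometric fibres. At $(t)$ they are the degrees $\chi(1)$. \qed

\section{Proof of the presentation}\label{s:presentation}

It remains to prove Theorem~\ref{thm:presentation}. From the preceding three sections we only use Lemmas~\ref{lem:minimal} and~\ref{lem:matrix}. The strategy is that of \cite{BeYu,BeRi,LuYu,Go,Et3}.

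\subsection{The Hecke category}

We consider characters $\chi:Y\to\OO^\times$ of finite order prime to $q\ell$. Let $\Phi_\chi=\{\alpha:\chi(\alpha^\vee)=1\}$, and let $R_\chi$ be the completion of $\OO[Y]$ at the maximal ideal defined by $\chi$. The map $e^y\mapsto\chi(y)e^y$ identifies $R_\chi$ with $R$, compatibly with the elements of $W$ and $WF$ which fix $\chi$.

For an $F$-stable $W$-orbit $\oo$ of such characters, let $\Hk_\oo$ be the ind-completed category of free monodromic sheaves on $\mathbf U\backslash\G/\mathbf U$ with monodromy in $\oo$. Here $\mathbf U$ is the unipotent radical of the Borel subgroup. This is a stable monoidal category with unit $\bigoplus_{\chi\in\oo}\one_\chi$, where $\End(\one_\chi)=R_\chi$. It is compactly generated by the standard objects $\Delta_{w,\chi}\in\one_{w\chi}\Hk_\oo\one_\chi$, and it contains costandard objects $\nabla_{w,\chi}$. We omit $\chi$ when it is clear. We use the following basic properties \cite{BeYu,BeRi,Go,Et1}.
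\begin{enumerate}[(H1)]
\item We have $\Delta_1=\nabla_1=\one$, and $\Delta_v\Delta_w\simeq\Delta_{vw}$ when the lengths add. The object $\nabla_{w^{-1}}$ is inverse to $\Delta_w$.
\item The module $\Hom(\Delta_{v,\chi},\nabla_{w,\chi}[i])$ is zero unless $v=w$ and $i=0$, in which case it is free of rank one over $R_\chi$. Conjugation by $\Delta_w$ induces $w:R_\chi\to R_{w\chi}$.
\item For a simple reflection $s=s_\alpha$, the cone of a generator $\Delta_{s,\chi}\to\nabla_{s,\chi}$ is isomorphic to the cone of $e^{\alpha^\vee}-1$ on $\one_\chi$. In particular, $\Delta_{s,\chi}\simeq\nabla_{s,\chi}$ if $\alpha\notin\Phi_\chi$.
\item The functor $F_*$ is a monoidal autoequivalence. It sends $\Delta_w$ to $\Delta_{F(w)}$ and induces $F$ on the rings $R_\chi$.
\end{enumerate}
An object is \emph{tilting} if it is an iterated extension of standard objects, and also of costandard objects.

\begin{theorem}[Eteve \cite{Et1,Et2}, Zhu \cite{Zh}]\label{thm:trace}
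The sum over $\oo$ of the categorical traces of $F_*$ on $\Hk_\oo$ is equivalent to the derived category of $\OO\G^F$. Up to shift, the standard objects are sent to the $\chi$-parts of the complexes $\mathrm{R}\Gamma_c(Y(\dot w),\OO)$ of the Deligne--Lusztig varieties, and $R_\chi$ acts on them through the finite torus $\mathbf T^{wF}$. Tilting objects are sent to projective modules in degree $0$.
\end{theorem}

Eteve works over $\overline\Z_\ell$; the objects are defined over $\OO$, and the assertions can be checked after this faithfully flat extension.

We also use the standard formula for morphisms in a categorical trace (see \cite{GHW,Zh}). Let $\T$ be an $F_*$-stable full monoidal subcategory of compact dualisable generators, whose morphism complexes are $\OO$-flat and concentrated in degree $0$. Then the complex of morphisms between the traces of $M,N\in\T$ is the complex $C(M,N)$ of \eqref{eq:hochschild}. On $H_0$, the composition is that of $\Tr(\T,F_*)$.

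\subsection{Reduction to one character}

We apply \S\ref{ss:minimal} to $W$ acting on $\oo$, with the subsystems $\Phi_\chi$.

\begin{lemma}\label{lem:additive}
If $n_\chi(vw)=n_{w\chi}(v)+n_\chi(w)$, then $\Delta_{v,w\chi}\Delta_{w,\chi}\simeq\Delta_{vw,\chi}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:minimal}(i) and induction on $l(v)$, we may assume that $v=s$ is simple. If $l(sw)>l(w)$, use (H1). Otherwise Lemma~\ref{lem:minimal}(i) and the hypothesis force $n_{w\chi}(s)=0$. Then $\Delta_s\simeq\nabla_s$, and $\Delta_s\Delta_w\simeq\nabla_s\Delta_s\Delta_{sw}\simeq\Delta_{sw}$.
\end{proof}

Fix $\chi\in\oo$, and set $\Psi=\Phi_\chi$ and $S=R^{W_\Psi}$. Let $\Hk^\circ$ be the thick subcategory generated by the $\Delta_{w,\chi}$ for $w\in W_\Psi$. It satisfies (H1)--(H3) for the Coxeter system $(W_\Psi,\Sigma_\Psi)$. Indeed, $n_\chi$ is the length function of this system, so (H1) follows from Lemma~\ref{lem:additive}. Property (H2) is inherited. Property (H3) follows by conjugation, using Lemma~\ref{lem:minimal}(iii). Until the end of \S\ref{ss:functor}, lengths refer to this system.

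By (H3), the $\Delta_w$ of length at most $n$ generate the same thick subcategory as the $\nabla_w$ of length at most $n$, and $\Delta_w\simeq\nabla_w$ modulo shorter terms. So the two families are dual exceptional collections over $R$, and the usual theory of tilting objects applies. Tilting objects are stable under summands. Their morphism complexes are free $R$-modules in degree $0$. Standard filtrations can be ordered with the longest elements first, and costandard ones with the shortest first. An indecomposable tilting object is determined by a longest $w$ occurring in it.

For $s=s_\alpha\in\Sigma_\Psi$, let $T_s$ be the fibre product of $\nabla_s$ and $\one$ over the cone in (H3). We have triangles
\begin{equation}\label{eq:Ts}
\Delta_s\to T_s\to\one,\qquad\one\to T_s\to\nabla_s,
\end{equation}
and the composite $\one\to T_s\to\one$ is $a_\alpha$. It follows that $\Hom(\one,\Delta_s[1])\simeq R/a_\alpha$, and that $T_s$ is the extension defined by any generator. This characterisation gives $\Delta_sT_s\simeq T_s\simeq T_s\Delta_s$, and shows that $T_s$ is self-dual.

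Let $\T^\circ$ be generated by the $T_s$ under products, sums and summands. By \eqref{eq:Ts}, its objects are tilting. Each indecomposable object is a summand of a product along a reduced word.

\subsection{The Soergel functor}\label{ss:functor}

\begin{proposition}\label{prop:soergel}
\begin{enumerate}[(i)]
\item There is a monoidal equivalence $\T^\circ\simeq\B(\Psi)$ which is the identity on $R$.
\item A monoidal autoequivalence of $\B(\Psi)$ which induces on $R$ an automorphism $g$ normalising $\Sigma_\Psi$ is monoidally isomorphic to $g_*$.
\item Every monoidal automorphism of the identity functor is conjugation by a unit of $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
We will use the Amitsur complex, whose term of degree $n$ is the group of units of $R^{\otimes_S(n+1)}$. It has no cohomology in positive degrees. To see this, filter it by the powers of the maximal ideal of $S$. The additive layers are acyclic by faithfully flat descent. The top layer is acyclic because the $k$-algebra $R\otimes_Sk$ has an augmentation.

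\smallskip\noindent\emph{The big tilting object.}
Let $\Xi$ be the indecomposable tilting object attached to the longest element $w_0$. We show that $\Delta_s\Xi\simeq\Xi$. The object $\Xi$ is a summand of a product beginning with $T_s$. Since $\Delta_sT_s\simeq T_s$, we have $\Xi\simeq\Delta_s\Xi'$ for an indecomposable tilting object $\Xi'$, in which $w=sw_0$ occurs.

Suppose that $\Xi'\not\simeq\Xi$. Then $w$ is a longest element in $\Xi'$, so a generator $\Delta_w\to\nabla_w$ factors through $\Xi'$. The triangle $\Xi\to T_s\Xi'\to\Xi'$ splits, so this generator factors through $T_s\nabla_w\to\nabla_w$. But $\Hom(\Delta_w,\nabla_s\nabla_w)=0$, so by \eqref{eq:Ts} the generator is divisible by $a_\alpha$. This is absurd.

Thus $\Delta_s\Xi\simeq\Xi$, and symmetrically $\Xi\Delta_s\simeq\Xi$. In the Grothendieck ring $\Z W_\Psi$ we get $[\Xi]=\sum_ww$.

Let $\mathcal E\supseteq\T^\circ$ consist of the iterated extensions of products of the $\Delta_s^{\pm1}$. For $M\in\mathcal E$, the object $M\Xi$ is a sum of copies of $\Xi$, and $\RHom(\Xi,M)$ lies in degree $0$. So $\V=\Hom(\Xi,-)$ is an exact functor from $\mathcal E$ to $R$-bimodules. It sends $\Delta_w$ and $\nabla_w$ to the graph bimodule $R^{(w)}$. Let $\varepsilon:\Xi\to\one$ and $\iota:\one\to\Xi$ be generators.

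\smallskip\noindent\emph{Its endomorphisms.}
The bimodule $E=\End(\Xi)$ is filtered by the $R^{(w)}$, each occurring once. The filtration splits over $\Frac R$, so $S$ acts centrally. We get a map $R\otimes_SR\to E$ between free right $R$-modules of the same rank, and we show that it is an isomorphism.

Let $z\in R\otimes_SR$ be the Casimir element of the pairing (R2). It commutes with $R$, and its image under multiplication is $d$. Its image in $E$ therefore lies in the bottom piece $R\,\iota\varepsilon$ of the costandard filtration. Write this image as $c\,\iota\varepsilon$. Composing with $\varepsilon$ gives $d=c\,\varepsilon\iota$.

The map $\varepsilon$ lifts to each $T_s$, so $a_\alpha$ divides $\varepsilon\iota$ for every simple root $\alpha$. Conjugating by the $\Delta_w$ shows that the ideal $(\varepsilon\iota)$ is $W_\Psi$-stable. As the $a_\alpha$ for $\alpha\in\Psi^+$ are pairwise coprime, $d$ divides $\varepsilon\iota$. Hence $c$ is a unit, and $z$ has non-zero image in $E\otimes_Rk$. Now $z$ spans the socle of the local Frobenius algebra $R\otimes_Sk$. So $R\otimes_Sk\to E\otimes_Rk$ is injective, and $E=R\otimes_SR$ by Nakayama's lemma.

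\smallskip\noindent\emph{Products.}
Choose a section $\delta:\Xi\to\Xi\Xi$ of $\varepsilon\Xi$. For $M,N\in\mathcal E$, define
\[
\beta:\V(M)\otimes_R\V(N)\to\V(MN),\qquad f\otimes g\mapsto(fg)\circ\delta.
\]
We show that $\beta$ is bijective. By exactness, we may assume that $M$ is a product of the $\Delta_s^{\pm1}$. It is then enough to show that $f\Xi\circ\delta$ is invertible when $f$ generates $\V(M)$.

The rule $f\mapsto f\Xi\circ\delta$ defines a morphism of exact functors on $\mathcal E$,
\[
k\otimes_R\V(M)\longrightarrow\Hom(\Xi,M\Xi)\otimes_Ek.
\]
Both functors have one-dimensional values on products of the $\Delta_s^{\pm1}$, and both kill left multiplication by $a_\alpha$. So, for such a product $M$, the maps $M\to T_sM\leftarrow\Delta_sM$ become injections with the same image under either functor. Hence our morphism is bijective at $M$ if and only if it is bijective at $\Delta_sM$. It is bijective at $\one$, which proves the claim.

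It follows that $\V(\Xi^n)$ is free of rank one over $R^{\otimes_S(n+1)}$, generated by any iterate of $\delta$. The two iterates $\Xi\to\Xi^3$ differ by a unit. Comparing the five iterates $\Xi\to\Xi^4$ shows that this unit is an Amitsur $3$-cocycle. Multiplying $\delta$ by a unit changes the cocycle by a coboundary. So we may make $\delta$ coassociative, and then $\V$ is monoidal.

\smallskip\noindent\emph{Proof of (i).}
A monoidal functor preserves duals, so it suffices to check full faithfulness on $\Hom(M,\one)$ for $M\in\T^\circ$. There is a triangle $M'\to M\to\one^{\oplus n}$, with $M'$ filtered by the $\Delta_w$ for $w\neq1$. It identifies both $\Hom(M,\one)$ and $\Hom(\V M,R)$ with $R^n$.

By \eqref{eq:Ts}, $\V(T_s)$ embeds in $R\oplus R^{(s)}$. After rescaling the generators, its image has right basis $(1,1)$, $(a_\alpha,0)$. By (R1), this bimodule is $B_s$.

\smallskip\noindent\emph{Proof of (ii).}
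We may assume that $g=1$. Call the autoequivalence $\Theta$. The object $\Xi$ is the only indecomposable one whose products with any object, on either side, are sums of copies of itself. So there is an isomorphism $j:\Xi\to\Theta\Xi$. Transported by $j$, the map $\Theta(\delta)$ is another coassociative generator of $\V(\Xi\Xi)$. It differs from $\delta$ by an Amitsur $2$-cocycle. After multiplying $j$ by a unit, the two maps agree. Then $f\mapsto\Theta(f)\circ j$ is a monoidal isomorphism $\V\simeq\V\Theta$.

\smallskip\noindent\emph{Proof of (iii).}
By naturality with respect to $\delta$, the value of the automorphism on $\Xi$ is an Amitsur $1$-cocycle. It is therefore of the form $u\otimes u^{-1}$. This value determines the automorphism, because $\V$ is faithful.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:presentation}}

Let $(\Psi,\varphi)$ be a datum. We apply the above to the reductive group that it defines, with $\chi=1$. Proposition~\ref{prop:soergel}(i) gives (a). By (H4) and the characterisation of $T_s$, the functor $F_*$ preserves $\T^\circ$. By Proposition~\ref{prop:soergel}(ii) it acts there as $\varphi_*$.

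By Theorem~\ref{thm:trace}, the trace of $P$ is a projective module, with endomorphism complex $C(P,P)$. It generates the summand of the derived category generated by the complexes $\mathrm{R}\Gamma_c(Y(\dot w),\OO)$ with $\chi=1$. This summand is the sum of the unipotent blocks \cite{BrMi}, which gives (b).

In characteristic zero, $S$ acts on the $\vartheta$-isotypic part of the cohomology of $Y(\dot w)$ through the character $\vartheta$ of the finite torus. A point $x$ as in (c) is alone in its $W_\Psi$-orbit, and corresponds to a central $\ell$-element of the dual group. The characters in question form the Lusztig series of this element, which gives (c).

We return to $\G$ and prove (d). Fix $\oo$ and $\chi\in\oo$, and let $\Psi=\Phi_\chi$. The stabiliser of $\chi$ is $W_\Psi\rtimes\Omega$, where $\Omega$ consists of its minimal elements. The group $\Omega$ embeds in the torsion subgroup of $X/\Z\Phi$ \cite{St2}, so it is an $\ell'$-group. For $\chi'\in\oo$, choose $\pi$ minimal at $\chi$ with $\pi\chi=\chi'$, and set $\psi_{\chi'}=\Delta_{\pi,\chi}$. Let
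\[
\T_\chi=\bigoplus_{\omega\in\Omega}\T^\circ\Delta_\omega,\qquad
\T=\bigoplus_{\chi',\chi''\in\oo}\psi_{\chi'}\T_\chi\psi_{\chi''}^{-1}.
\]
The summands are orthogonal by (H2). By Lemma~\ref{lem:additive} and the characterisation of the $T_s$, the category $\T$ is monoidal and $F_*$-stable. It consists of tilting objects and generates $\Hk_\oo$. By Theorem~\ref{thm:trace} and Lemma~\ref{lem:matrix}, the category of finitely generated projective $\OO\G^F$-modules is the sum over $\oo$ of the idempotent completions of the categories $\Tr(\T_\chi,\Theta)$. Here $\Theta$ is $F_*$ followed by conjugation by a minimal standard object.

In $\Tr(\T_\chi,\Theta)$, the components of $\omega$ and $\omega'$ are orthogonal unless $\omega'=\gamma\omega\Theta(\gamma)^{-1}$ for some $\gamma\in\Omega$. In that case, $Z=\Delta_\gamma$ makes every object of one component isomorphic to an object of the other. So $\OO\G^F$ is Morita equivalent to a product of algebras $\End(P\Delta_\omega)$.

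Fix $\omega$, and let $\Theta_\omega=\Delta_\omega\Theta(-)\Delta_\omega^{-1}$. It acts on $R$ by some $\varphi\in WF$, and $(\Psi,\varphi)$ is a datum. Let $\Gamma$ be the centraliser of $\varphi$ in $\Omega$. The algebra $\End(P\Delta_\omega)$ is graded by $\Gamma$, according to the component containing $Z$. By Proposition~\ref{prop:soergel}(ii), its identity component is $A(\Psi,\varphi)$. For $\gamma\in\Gamma$, isomorphisms $\Delta_\gamma P\simeq P\Delta_\gamma\simeq P\,\Theta_\omega\Delta_\gamma$ define a unit $u_\gamma$ of degree $\gamma$.

Conjugation by $u_\gamma$ is induced by the functor $\Delta_\gamma(-)\Delta_\gamma^{-1}\simeq\gamma_*$, together with a monoidal isomorphism $\gamma_*\varphi_*\simeq\varphi_*\gamma_*$. By Proposition~\ref{prop:soergel}(iii), this isomorphism differs from the canonical one by conjugation by some $u\in R^\times$. On the trace, such a change replaces $[Z,f]$ by $[\one,u]\circ[Z,f]\circ[\one,u^{-1}]$, where $u$ acts by left multiplication. Thus $u_\gamma$ induces the action of $\gamma$ from \S\ref{ss:soergel}, up to an inner automorphism. After multiplying $u_\gamma$ by a unit of $A(\Psi,\varphi)$, it induces exactly that action. The elements $u_\gamma u_{\gamma'}u_{\gamma\gamma'}^{-1}$ are then central in $A(\Psi,\varphi)$, and $\End(P\Delta_\omega)\simeq A(\Psi,\varphi)\rtimes_c\Gamma$. \qed

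\end{document}
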